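# A mixed P = W theorem for arbitrary smooth projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth complex projective variety and $G$ any connected complex reductive group. On the ordinary cohomology of the moduli space of $G$-local systems on $X$, we determine how the Betti weight filtration is related to the perverse filtration of the Hitchin morphism. One inclusion of $P=W$ always holds. The failure of the other is measured exactly by a second pair of filtrations: the weight filtration of the Dolbeault space and the perverse filtration of the Betti space. The identity extends to coefficients in mixed Hodge modules.

## Introduction

A smooth complex projective variety $X$ and a connected complex reductive group $G$ determine two moduli spaces. The Betti space $M_{\rm B}=\operatorname{Hom}(\pi_1(X),G)/\!/G$ is affine. The Dolbeault space $M_{\rm Dol}$ parametrizes semistable $G$-Higgs bundles with vanishing rational Chern classes, and carries the proper Hitchin morphism $h\colon M_{\rm Dol}\to A$. Non-abelian Hodge theory identifies their underlying topological spaces [Hit87, Sim94]. We write $M$ for this common space.

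The $P=W$ conjecture of de Cataldo, Hausel and Migliorini [dCHM12] predicts that the perverse filtration of $h$ is the weight filtration of $M_{\rm B}$ with its indices halved. For curves, $G=\mathrm{GL}_n$ and coprime degree, it was proved in [MS24, HMMS22, MSY25]. Su [Su26] treats all reductive groups on punctured curves with generic local monodromy, in intersection cohomology.

### $P=W$ for singular moduli spaces

Much less is known once reducible local systems are present. De Cataldo and Maulik [dCM20] proposed a version in intersection cohomology. Felisetti and Mauri [FM22] settled it for $\mathrm{GL}_n$ and $\mathrm{SL}_n$ in genus one, and in genus two and rank two, and they also treated ordinary cohomology. In higher dimension, $P=W$ is known for abelian varieties [BKU23]. Bolognese, Felisetti, Gross, Küronya, Nam and Ulirsch [BFGKNU26] prove it for the component of the trivial representation when $\pi_1(X)$ is nilpotent. That component is homeomorphic to a finite quotient of a torus.

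For general $X$ the space $M$ is reducible and singular, and $P=W$ can fail even for a virtually abelian fundamental group (Section 6). We prove the identity that replaces it.

Let $Z\subseteq M$ be any union of irreducible components. Its dimension is even (Proposition 2.6), say $2r$. Each of the two algebraic structures puts a weight filtration on $H^d(Z,\mathbb Q)$, denoted $W^{\rm B}$ and $W^{\rm Dol}$. Each also has a proper map to an affine variety, namely $h$ and the identity, and therefore a perverse filtration:
$$P^{\rm Dol}_k=\operatorname{Im}\big(H^d(A,{}^p\tau_{\le k+r}h_*\mathbb Q_Z)\to H^d(Z,\mathbb Q)\big),$$
$$P^{\rm B}_m=\operatorname{Im}\big(H^d(Z,{}^p\tau_{\le m+2r}\mathbb Q_Z)\to H^d(Z,\mathbb Q)\big).$$
The classical statement is $P^{\rm Dol}_k=W^{\rm B}_{2k}=W^{\rm B}_{2k+1}$. The general one involves all four filtrations.

**Theorem A.** *For every $X$, $G$, $Z$ and $d$, there is a decomposition*
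$$H^d(Z,\mathbb C)=\bigoplus H^{a,m,b,k}$$
*whose four indices split $W^{\rm B}$, $P^{\rm B}$, $W^{\rm Dol}$ and $P^{\rm Dol}$, in this order, and such that $H^{a,m,b,k}=0$ unless*
$$a-2k=(b-d)-m.$$
*In particular, for every $j$ the following subspaces of $H^d(Z,\mathbb Q)$ are equal:*
$$\sum_{a+m\le j}W^{\rm B}_a\cap P^{\rm B}_m\;=\sum_{b+2k\le j+d}W^{\rm Dol}_b\cap P^{\rm Dol}_k .$$

The two sides of the relation $a-2k=(b-d)-m$ are never negative. This gives one half of the conjecture unconditionally, and a criterion for the other half.

**Theorem B.** *For every $X$, $G$, $Z$ and $d$, the following inclusions hold in $H^d(Z,\mathbb Q)$:*
$$W^{\rm B}_{2k}=W^{\rm B}_{2k+1}\subseteq P^{\rm Dol}_k\qquad\text{and}\qquad W^{\rm Dol}_{d+m}\subseteq P^{\rm B}_m .$$
*The first is an equality for all $k$ if and only if the second is an equality for all $m$.*

If $Z$ is a connected rational homology manifold, then $\mathbb Q_Z[2r]$ is perverse and pure. The second inclusion is then an equality of trivial filtrations, so $P=W$ holds. This contains [BFGKNU26, Theorem A].

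### Coefficients

In Section 2 we define *twistor complexes*. Roughly, these are complexes of mixed Hodge modules for both algebraic structures that are constant along twistor lines. For such a complex $K$ we define $P^{\rm B}_m$ and $P^{\rm Dol}_k$ by ${}^p\tau_{\le m}K$ and ${}^p\tau_{\le k}h_*K$, without shifts.

**Theorem C.** *The conclusion of Theorem A holds for $H^d(M,K)$ and for $H^d_c(M,K)$, for every twistor complex $K$.*

**Corollary D.** *Let $X$ and $G$ be arbitrary.*

1. *The numbers $\dim H^{a,m,b,k}$ in Theorem A are determined by the Betti variety $Z_{\rm B}$. In particular, the graded dimensions of $P^{\rm Dol}$ and $W^{\rm Dol}$ on $H^*(M)$ depend only on $\pi_1(X)$ and $G$.*
2. *On the intersection cohomology of every irreducible component of $M$, with the normalization used above for $Z$, one has $P^{\rm Dol}_k=W^{\rm B}_{2k}=W^{\rm B}_{2k+1}$.*

The main construction lifts the Betti weights from cohomology to the complex $h_*K$ on the Hitchin base. It rests on the fact that the direction of $h$ at infinity is determined by the growth of regular functions on $M_{\rm B}$. This fact is due to Huang and Su [HS26, Theorem B(1)], who use it for the geometric $P=W$ conjecture. We include a different, short proof in the spirit of [Par12, KNPS15, Moc16, SS25]. The weights are then computed at the generic point of each support, using the Hodge–Riemann relations and a variant of Ngô's freeness theorem [Ngo10]. The idea of correcting $P=W$ by a second perverse filtration appears in Davison's conjecture for moduli stacks on curves [Dav21].

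### Structure of the paper

Section 1 collects facts on truncations. Section 2 introduces twistor complexes and describes their pure constituents. Section 3 constructs the Betti grading of $h_*K$, and Section 4 computes it in the pure case. The main results are proved in Section 5. Section 6 works out an example.

## 1. Weight truncations and perverse truncations

Varieties are reduced and sheaf operations are derived. We use Saito's mixed Hodge modules [Sai88, Sai90].

The *constituents of type $(m,w)$* of $K\in D^b\mathrm{MHM}(Y)$ are the summands in the decomposition of $\operatorname{Gr}^W_w{}^pH^mK$ by strict support. The complex has *weights $\le k$* if $w\le m+k$ for all constituents, and *weights $>k$* if $w>m+k$ for all of them. There are no nonzero morphisms from the first kind to the second. The functors $f^*,f_!$ preserve upper bounds on weights, and $f_*,f^!$ preserve lower bounds.

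A *weight truncation* is a morphism $K_{\le k}\to K$ whose source has weights $\le k$ and whose cone has weights $>k$ (compare [Bon10]). By the vanishing just recalled, any two of them factor through each other. We call one *minimal* if it identifies ${}^pH^mK_{\le k}$ with $W_{k+m}\,{}^pH^mK$ for all $m$.

**Lemma 1.1.** *Minimal weight truncations exist.*

*Proof.* Represent $K$ by a complex $K^\bullet$ with boundaries $B^m\subseteq K^m$. Pure Hodge modules are semisimple, so $\operatorname{Gr}^W_{k+m}B^m$ has a complement in $\operatorname{Gr}^W_{k+m}K^m$. Let $S^m\subseteq W_{k+m}K^m$ be its preimage. By strictness, $dS^{m-1}=W_{k+m-1}B^m=S^m\cap B^m$ and $S^m+W_{k+m}B^m=W_{k+m}K^m$. So $S^\bullet$ is a subcomplex with the required cohomology. ∎

Call a constructible complex *integral* if, on the strata of some stratification, its cohomology sheaves are local systems containing a lattice.

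**Lemma 1.2.** *Let the group $\mathbb C$ act continuously on a variety $Y$. The class of constructible complexes that are locally constant along the orbits is stable under perverse truncations and under subquotients of perverse sheaves. The same holds for the class of integral complexes.*

*Proof.* Both classes are stable under shifts, cones and ordinary truncations. They are also stable under the four operations for open and closed embeddings, taken invariant in the first case. It suffices to show that each class is generated, as a triangulated category, by the simple perverse sheaves it contains. We use noetherian induction on $Y$.

Given $K$ in the class, let $j\colon U\to Y$ be the set of points near which $Y$ is a topological manifold and $K$ is locally constant. It is open, dense and a union of Whitney strata, hence Zariski open. In the first case it is invariant. Up to objects supported on $Y\setminus U$, the complex $K$ is an iterated extension of shifts of sheaves $j_!L$, where $L$ is a simple local system on a component of $U$, of dimension $n$ say.

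The perverse sheaf $L[n]$ is simple. Its intermediate extension is obtained from $j_*L[n]$ by a perverse truncation on $Y\setminus U$ [BBD82, 1.4.23], so it lies in the class by induction. It differs from $j_!L[n]$ by an object of the class supported on $Y\setminus U$. ∎

Let $\mathbb C^*$ act on a vector space $A$ with positive weights. A complex on $A$ is *conic* if it is locally constant along the orbits.

**Lemma 1.3.** *On conic complexes of mixed Hodge modules, $R\Gamma$ and $R\Gamma_c$ preserve both upper and lower bounds on weights.*

*Proof.* On such complexes $R\Gamma=i_0^*$ and $R\Gamma_c=i_0^!$, where $i_0$ is the inclusion of the origin. ∎

## 2. Non-abelian Hodge correspondence and twistor complexes

### 2.1. The Hodge moduli space

We use the following results of Simpson [Sim94], [Sim97, §4]. There is a quasi-projective moduli space $\lambda\colon M_{\rm Hod}\to\mathbb A^1$ of $\lambda$-connections, with fibres $M_{\rm Dol}$ over $0$ and $M_{\rm dR}$ over $1$. The Riemann–Hilbert correspondence is an analytic isomorphism $M_{\rm dR}\cong M_{\rm B}$. Every harmonic bundle defines a holomorphic *preferred section* of $\lambda$. These sections give a homeomorphism $M\times\mathbb C\cong M_{\rm Hod}$, functorial in $X$ and $G$. Let $\mathrm{pr}\colon M_{\rm Hod}\to M$ be the projection. The group $\mathbb C^*$ acts on $M$ by scaling the Higgs field.

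A *twistor subvariety* is a $\mathbb C^*$-stable subset $Z\subseteq M$ such that $Z$ is Zariski closed in $M_{\rm B}$ and $Z\times\mathbb C$ is Zariski closed in $M_{\rm Hod}$. The irreducible components of a variety are the closures of the connected components of its topological manifold locus. So the components of $Z$ are the same for all the algebraic structures, and they are twistor subvarieties.

### 2.2. Twistor complexes

**Definition 2.1.** A *twistor complex* is a complex $K$ of sheaves of $\mathbb Q$-vector spaces on $M$, together with lifts $K_{\rm B}\in D^b\mathrm{MHM}(M_{\rm B})$ of $K$ and $K_{\rm Hod}\in D^b\mathrm{MHM}(M_{\rm Hod})$ of $\mathrm{pr}^*K$. Writing $K_{\rm Dol}$ and $K_{\rm dR}$ for the restrictions of $K_{\rm Hod}$, we require:

* (T1) $K$ is integral and locally constant along the $\mathbb C^*$-orbits.
* (T2) For every $k$, the weight truncations of $K_{\rm B}$ and $K_{\rm dR}$ factor through each other as morphisms of complexes of sheaves to $K$.

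**Lemma 2.2.** *Let $K$ be a twistor complex.*

1. *The lifts $K_{\rm B}$, $K_{\rm dR}$ and $K_{\rm Dol}$ define the same perverse truncations of $K$ and the same weight filtration on ${}^pH^mK$. The constituents are restrictions of those of $K_{\rm Hod}$, shifted by $[-1]$, and their supports are twistor subvarieties.*
2. *The minimal weight truncations of $K_{\rm B}$ and $K_{\rm Dol}$ factor through each other as morphisms of complexes of sheaves.*
3. *The truncations ${}^p\tau_{\le m}K$ and ${}^p\tau_{>m}K$ are twistor complexes.*

*Proof.* Call a complex on $M_{\rm Hod}$ *horizontal* if it is pulled back by $\mathrm{pr}$. By Lemma 1.2, all subquotients of the perverse cohomology of $K_{\rm Hod}$ are horizontal. Let $i$ be the inclusion of a fibre of $\lambda$. On horizontal complexes the natural map $i^*(-1)[-2]\to i^!$ is an isomorphism, since this can be checked topologically. So $i^*$ preserves both bounds on weights. Moreover $i^*[-1]$ is t-exact on them, by the support conditions.

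This proves (1) for $K_{\rm Dol}$ and $K_{\rm dR}$. It extends to $K_{\rm B}$ by (T2), because perverse truncation is an analytic notion and $W_{k+m}\,{}^pH^mK$ is the image of ${}^pH^mK_{\le k}$. The constituents satisfy (T1) by Lemma 1.2.

A minimal weight truncation of $K_{\rm Hod}$ is horizontal. It therefore restricts to weight truncations of $K_{\rm Dol}$ and $K_{\rm dR}$ with the same underlying morphism. With (T2) this gives (2). Finally, (3) holds because perverse truncation takes minimal weight truncations to minimal ones. ∎

**Lemma 2.3.** *If $Z$ is a twistor subvariety, then $\mathbb Q_Z$ is a twistor complex. So is $IC_Z$ if $Z$ is irreducible.*

*Proof.* The intersection complex is a topological invariant and is pure, so it satisfies the definition.

For $\mathbb Q_Z$ only (T2) needs proof. Build a smooth proper hypercovering $\epsilon_i\colon Z_i\to Z$ by the inductive procedure of [Del74, §6.2], using functorial resolution at every step. Functorial resolution commutes with analytification and with analytic isomorphisms [BM97, Tem12]. So the hypercoverings of $Z_{\rm B}$ and $Z_{\rm dR}$ are analytically isomorphic. The complex $\epsilon_{i*}\mathbb Q[-i]$ is pure of weight $-i$. Hence the fibre of the map from $\mathbb Q_Z$ to the totalization of the terms with $i\le n$ is a weight truncation for $k=-n-1$. For $k\geq0$ the identity is one. ∎

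### 2.3. Reduction to curves

Choose a smooth projective curve $C$ of genus at least two and a map $C\to X$ that is surjective on fundamental groups. Choose an embedding $G\subseteq\mathrm{GL}_n$. The induced map $f\colon M(X,G)\to M(C,\mathrm{GL}_n)$ is finite on Betti spaces [Vin96]. By §2.1 it is proper with finite fibres on Hodge spaces, hence finite there too.

So $f_*$ is t-exact, preserves weights and takes twistor complexes to twistor complexes. Any two proper maps from $M_{\rm Dol}(X,G)$ to affine varieties define the same perverse filtration, since each is the affinization followed by a finite map. Thus $f_*$ preserves all four filtrations.

*Until the end of §5.1 we take $X=C$ and $G=\mathrm{GL}_n$.* We put $A=\bigoplus_{k=1}^nH^0(C,K_C^k)$ and $h(E,\theta)=(\operatorname{tr}\theta^k)_k$. Fix a continuous function $|\cdot|$ on $A$ with $|t\cdot z|=|t|\,|z|$ whose unit level $S$ is a smooth sphere.

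The stable locus $M^s$ is hyperkähler for the $L^2$ metric. Its complex structures $I$ and $J$ are the Dolbeault and de Rham structures, and the trivialization of $M_{\rm Hod}$ is smooth over it [Hit87, Sim97]. The holomorphic symplectic form of $M^s_{\rm Dol}$ has weight one under $\mathbb C^*$. The variety $M_{\rm Dol}$ has symplectic singularities [Tir19].

**Lemma 2.4.** *There is a constant $c$ such that every harmonic bundle of rank $n$, with Chern connection $\nabla$, satisfies*
$$\|\theta\|_{L^\infty}+\|\nabla\theta\|_{L^2}+\|[\theta,\theta^*]\|_{L^2}\le c\,(1+|h(E,\theta)|).$$

*Proof.* Hitchin's equation gives a Bochner inequality
$$\Delta|\theta|^2\ge c_1\big(|\nabla\theta|^2+|[\theta,\theta^*]|^2\big)-c_2|\theta|^2$$
with $c_1>0$. A normal nilpotent matrix is zero, so by homogeneity $|\theta|^2\le c_3(|[\theta,\theta^*]|+|h|^2)$. At a maximum of $|\theta|$ these inequalities give the first bound. Integrating the Bochner inequality gives the other two. ∎

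**Lemma 2.5.** *There is an ample class $\omega\in H^2(M_{\rm Dol},\mathbb Q)$ which has Hodge type $(2,2)$ on $M_{\rm B}$.*

*Proof.* The inverse determinant of cohomology of $E\otimes K_C^{1/2}$ defines an ample class $\omega$ [Fal93, Sim94]. Since $M$ has rational singularities, $IC_M[-\dim M]$ has no cohomology sheaf in degree one, so $H^2(M)\subseteq IH^2(M)$. Also $IH^2(M)\subseteq H^2(M^s)$, because $M\setminus M^s$ has codimension at least two. It therefore suffices to find the type of $\omega$ on $M^s$. There Grothendieck–Riemann–Roch gives
$$\omega=-\frac1{2n}\int_C\operatorname{ch}_2(\operatorname{End}\mathcal E)-\frac1{2n}\int_Cc_1(\mathcal E)^2,$$
where $\mathcal E$ is the twisted universal bundle. The first term has type $(2,2)$ by Shende's theorem on tautological classes [She17], applied to $\mathrm{PGL}_n$. The second is pulled back from the torus $\operatorname{Hom}(\pi_1(C),\mathbb C^*)$, whose $H^2$ has type $(2,2)$. ∎

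### 2.4. The constituents

The next proof plays the two complex structures against each other, as in Deligne's argument for jump loci [Sim97, §3].

**Proposition 2.6.** *Every irreducible twistor subvariety has even dimension. Let $P$ be a constituent of a twistor complex, of weight $w$, whose support $T$ has dimension $2s$. Then the Dolbeault and de Rham Hodge structures on a general stalk of $P$ coincide. Moreover there is a map $\pi\colon Y\to T$, which is a finite surjection from a normal irreducible variety in both the Betti and the Dolbeault structure, such that:*

1. *The Betti Hodge module $P$ is a summand of $V\otimes\pi_*IC_Y$, for a Hodge structure $V$ of weight $w-2s$.*
2. *$Y_{\rm Dol}$ has symplectic singularities. A positive power of the $\mathbb C^*$-action lifts to it and scales the symplectic form with positive weight. The components of $h\circ\pi$ Poisson commute.*

*Proof.* Let $T$ be an irreducible twistor subvariety. The direct sum maps from the spaces $M'=\prod M(C,\mathrm{GL}_{n_i})$ to $M$ are finite, and the images of their stable loci cover $M$. So for some $M'$ there is a component $T'$ of the preimage of $T$ that meets $M'^s$ and surjects onto $T$.

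A complex analytic subset of a manifold is smooth exactly where it is a differentiable submanifold. So the smooth locus $U$ of $T'\cap M'^s$ is the same for $I$ and $J$, and it is a hyperkähler submanifold. In particular $\dim T$ is even.

Now let $T$ be the support of $P$, and shrink $U$ to the locus where the pullback of $P$ is locally constant. Then $T'\setminus U$ is a twistor subvariety, so it has codimension at least two in $T'$.

The corresponding constituent of $K_{\rm Hod}$ gives a polarizable variation of Hodge structure on $U\times\mathbb C\subseteq M'_{\rm Hod}$. It is constant on each preferred section, as is every polarized variation on $\mathbb C$ [GS69]. This proves the assertion on stalks. It also shows that the period map $\Phi$ on the universal cover of $U$ is holomorphic for both $I$ and $J$. Then $d\Phi\circ(I-J)=0$, and $(I-J)^2=-2$, so $\Phi$ is constant. The monodromy is thus unitary. It preserves a lattice by (T1), so it is finite.

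Let $U'\to U$ be a connected finite cover killing the monodromy, and let $Y$ be the normalization of $T'$ in $U'$. The points of $Y$ over $x\in T'$ are the germs of connected components of the preimages in $U'$ of neighbourhoods of $x$. So both algebraic structures give the same topological space $Y$. The Betti variation defining $P$ has trivial monodromy on an open subset of $Y$, so it is constant by the theorem of the fixed part. This gives (1).

The symplectic form of $U'$ extends to a symplectic form on the smooth locus of $Y$, because $Y\setminus U'$ has codimension at least two. It extends to a resolution, because $M'_{\rm Dol}$ has symplectic singularities. A power of the action on $U$ lifts to $U'$, hence to $Y$.

Let $f,g$ be components of $h$ of weights $k,l$. Since $d\operatorname{tr}\theta^k=k\operatorname{tr}(\theta^{k-1}\dot\theta)$, Lemma 2.4 gives $|df|\le c(1+|h|)^{k-1}$ in the $L^2$ metric. The Poisson tensor of the hyperkähler manifold $U$ has constant norm, so
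$$|\{f,g\}_U|\le c\,(1+|h|)^{k+l-2}.$$
But $\{f,g\}_U$ is homogeneous of weight $k+l-1$. Going to infinity along orbits shows that it vanishes. ∎

## 3. The Hitchin morphism at infinity

### 3.1. Harmonic norms

Let $\mathbb K$ be a field of characteristic zero with a non-archimedean absolute value, and let $V$ be a representation of $\pi_1(C)$ over $\mathbb K$. A *harmonic norm* on $V$ is an equivariant family of norms $N_x$, for $x$ in the universal cover $\widetilde C$ outside the preimage of a finite set, which locally has the form
$$N_x\Big(\sum c_ie_i\Big)=\max_i|c_i|\,e^{u_i(x)}.$$
Here $(e_i)$ is a basis, the $u_i$ are harmonic functions, and $|du_i|$ is required to be uniformly bounded.

The multiset $\{u_i(y)-u_i(x)\}$ is the *relative position* of $N_x$ and $N_y$, and does not depend on the basis. So the multiset $\{du_i\}$ is well defined. We call it the *spectrum*. Harmonic norms extend to valued extensions of $\mathbb K$, with the same spectrum.

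**Lemma 3.1.** *The spectrum depends only on the character of $V$. It is zero if all traces have absolute value at most $1$.*

*Proof.* Let $V'\subseteq V$ be a subrepresentation, and let $\xi=\sum\xi_Ie_I$ generate its top exterior power. Locally
$$\psi(x):=\log N_x(\xi)=\max_I\Big(\log|\xi_I|+\sum_{i\in I}u_i(x)\Big).$$
So $\psi$ is subharmonic and Lipschitz, and extends subharmonically to $\widetilde C$. Deck transformations change it by constants. Its Laplacian is thus a nonnegative measure of total mass zero on $C$, so $\psi$ is harmonic. Hence, on each disc where the basis is defined, a single $I$ attains the maximum everywhere.

By Cramer's rule, $V'$ has a basis $e_i+\sum_{j\notin I}c_{ij}e_j$, for $i\in I$, with $|c_{ij}|e^{u_j}\le e^{u_i}$. So the induced norms on $V'$ and $V/V'$ are harmonic, with spectra $\{du_i\}_{i\in I}$ and $\{du_j\}_{j\notin I}$. We may therefore assume that $V$ is semisimple, and hence determined by its character.

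Let $N,N'$ be two harmonic norms on $V$. For $c>0$, apply the above to the diagonal in $(V,N)\oplus(V,cN')$. On a fixed small disc, each of the finitely many index sets $I$ attains the maximum for a closed set of values of $c$. By connectedness, the spectrum of $\max(N,cN')$ is independent of $c$. On that disc this norm is $N$ for small $c$ and $cN'$ for large $c$. So the spectra agree.

If the traces are bounded, the semisimple representation $V$ has bounded image, because the trace form on its image algebra is nondegenerate. So it preserves a norm. Over a spherically complete extension this norm is diagonalizable, and it is then a harmonic norm with spectrum zero. ∎

### 3.2. Limits of harmonic bundles

Let $\rho_\nu\in M$ be a sequence with $R_\nu:=|h(\rho_\nu)|\to\infty$ and $R_\nu^{-1}\cdot h(\rho_\nu)\to z\in S$. Let $\phi_1,\dots,\phi_n$ be the multivalued $1$-forms whose power sums are the components of $z$. All limits below are taken along a fixed nonprincipal ultrafilter.

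Let $\mathbb K$ consist of the complex sequences with $|c|:=\lim|c_\nu|^{1/R_\nu}<\infty$, modulo those with $|c|=0$. It is a non-archimedean valued field. Trivialize each flat bundle on $\widetilde C$ by a basis that is orthonormal at the base point. By Lemma 2.4, the monodromies define a representation on $V=\mathbb K^n$, and the harmonic metrics define norms $N_x(v)=\lim|v_\nu|_x^{1/R_\nu}$.

By the spectral theorem, any two of these norms have a common orthogonal basis. Their relative position is the limit of $R_\nu^{-1}$ times the logarithms of the singular values of parallel transport. It is Lipschitz in the two points.

**Lemma 3.2.** *The family $N$ is a harmonic norm with spectrum $\{-2\operatorname{Re}\phi_i\}$.*

*Proof.* Outside a finite set, the $\phi_i$ are locally holomorphic, and any two are identical or nowhere equal. On a small disc choose $u_i$ with $du_i=-2\operatorname{Re}\phi_i$. After reordering, there is an open cone of directions along which $du_1\ge\dots\ge du_n$, with equality only between identical forms.

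*Step 1. For a segment from $x$ to $y$ in such a direction, the relative position of $N_x$ and $N_y$ is $(u_i(y)-u_i(x))_i$.*

Put $\Phi_\nu=\theta_\nu/R_\nu$ and fix $\eta>0$. By Lemma 2.4 and Fubini's theorem, for each $\nu$ there is a parallel segment within distance $\eta$ on which
$$\int|\nabla\Phi_\nu|^2+R_\nu^2\,|[\Phi_\nu,\Phi_\nu^*]|^2\le c/\eta .$$
In a $\nabla$-parallel unitary frame, $\Phi_\nu(\partial_t)$ therefore converges uniformly to a continuous family of normal matrices. Flat sections solve $v'=R_\nu B_\nu v$, where $B_\nu=-(\Phi_\nu+\Phi_\nu^*)(\partial_t)$ converges uniformly to a Hermitian family with eigenvalues $u_i'$.

On the $k$-th exterior power, the top eigenvalue $\beta=u_1'+\dots+u_k'$ of the limit has constant multiplicity. Approximate its spectral projector to within $\varepsilon$ by a smooth family of orthogonal projectors $\Pi$. Because of the spectral gap, for small $\varepsilon$ and almost all $\nu$ the flow preserves the cone $|v-\Pi v|\le\sqrt\varepsilon\,|\Pi v|$. In this cone $(\log|v|)'\ge R_\nu(\beta-O(\sqrt\varepsilon))$, while every solution satisfies $(\log|v|)'\le R_\nu(\beta+o(1))$. So the propagator has norm $\exp(R_\nu\int\beta+o(R_\nu))$. Letting $\eta\to0$ proves the claim.

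*Step 2. The norms are locally diagonal in one basis.*

Take such a segment from $p$ to $q$, and let $x$ be near its midpoint. Choose a common orthogonal basis $e_i$ of $N_p$ and $N_q$. Normalize the $u_i$ so that $\log N(e_i)=u_i$ at both $p$ and $q$. Let $V_k$ be the span of $e_k,\dots,e_n$.

By Step 1 and the min–max principle, the relative position of $N_p$ and $N_x$ on $V_k$ dominates $(u_i(x)-u_i(p))_{i\ge k}$ term by term. The same holds from $x$ to $q$. The sums must add up to the change of volume of $V_k$ from $p$ to $q$, which is $\sum_{i\ge k}(u_i(q)-u_i(p))$. So all these inequalities are equalities.

Hence $N_x(e_k)\le e^{u_k(x)}$ for all $k$, and $N_x(e_1\wedge\dots\wedge e_n)=e^{\sum u_i(x)}$. This forces the $e_i$ to be orthogonal for $N_x$, with norms $e^{u_i(x)}$. ∎

### 3.3. Compactifications

Let $\overline M$ run through the projective varieties containing $M_{\rm B}$ as a dense open subset. Let $\widehat M=\varprojlim\overline M(\mathbb C)$, a compact Hausdorff space, and put $\partial\widehat M=\widehat M\setminus M$.

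**Proposition 3.3** (compare [HS26, Theorem B(1)]). *The map $|h|^{-1}\cdot h$ extends continuously over $\partial\widehat M$, giving $\hat h\colon\partial\widehat M\to S$. For compact $Q\subseteq S$, let $D_{\overline M}(Q)$ be the Zariski closure of the image of $\hat h^{-1}(Q)$ in $\overline M$. Then*
$$\hat h^{-1}(Q)=\varprojlim D_{\overline M}(Q).$$

*Proof.* Let $O$ be the countable ring of functions on $M$ generated over $\mathbb Q$ by traces. Let $\mathcal V\subseteq[0,\infty)^O\times S$ be the compact set of cluster points at infinity of
$$\rho\longmapsto\Big(\big(|f(\rho)|^{1/|h(\rho)|}\big)_{f\in O},\ |h(\rho)|^{-1}\cdot h(\rho)\Big).$$
Each $(v,z)\in\mathcal V$ comes from a sequence as in §3.2, and $v$ is the absolute value induced by the homomorphism $O\to\mathbb K$.

*Claim.* If $(v,z),(v',z')\in\mathcal V$ and $z\neq z'$, there are $f,g\in O$ with
$$v(g)>\max(1,v(f))\qquad\text{and}\qquad v'(f)>\max(1,v'(g)).\tag{3.1}$$

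By Lemmas 3.1 and 3.2, neither $v$ nor $v'$ is bounded by $1$. Taking a sum if necessary, we find $g_0$ with $v(g_0)>1$ and $v'(g_0)>1$. Define $c>0$ by $v'(g_0)=v(g_0)^c$.

Suppose that $v'=v^c$. Raise the first absolute value to the power $c$. The two valued fields then have a common extension over $O$, in which the two representations have the same character. By Lemmas 3.1 and 3.2, $z'=c\cdot z$. So $c=1$ and $z=z'$, a contradiction.

By symmetry we may thus assume $v(f_0)^c<v'(f_0)$ for some $f_0$. Choose integers $p>0$ and $q$ with $v(f_0)^p<v(g_0)^q$ and $v'(g_0)^q<v'(f_0)^p$. For large $l$, the elements $f=f_0^pg_0^l$ and $g=g_0^{q+l}$ satisfy (3.1). This proves the claim.

Every $y\in\partial\widehat M$ is the limit of a net in $M$ that also converges to some $(v,z)\in\mathcal V$. The map $(1:f:g)\colon M_{\rm B}\to\mathbb P^2$ extends to a morphism on some $\overline M$. The two conditions in (3.1) force its value at the corresponding boundary points to be $(0:0:1)$ and $(0:1:0)$, respectively. So $z$ is determined by $y$, which gives the continuous extension.

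Now suppose $\hat h(y')\notin Q$, and choose $(v',z')$ belonging to $y'$. By compactness, finitely many pairs $(f,g)$ separate $(v',z')$, as in (3.1), from all $(v,z)$ with $z\in Q$. On a suitable $\overline M$, the union of the fibres over $(0:0:1)$ of the associated morphisms is Zariski closed. It contains the image of $\hat h^{-1}(Q)$ and misses that of $y'$. ∎

### 3.4. The Betti grading

For a mixed Hodge structure $H$, Deligne's splitting gives $H_{\mathbb C}=\bigoplus_aH^{[a]}$, where $H^{[a]}=\bigoplus_{p+q=a}I^{p,q}$. This grading splits $W$. It is exact and compatible with tensor products.

Call $K\in D^b\mathrm{MHM}(M_{\rm B})$ *monodromic* if its underlying complex is constructible on $M_{\rm Dol}$ and locally constant along the $\mathbb C^*$-orbits. Then $F=h_*K$ is a conic constructible complex on $A$.

**Proposition 3.4.** *For monodromic $K$ there is a decomposition $F_{\mathbb C}=\bigoplus_aF^{[a]}$. It is functorial in $K$ and compatible with shifts and with tensor products by Hodge structures. Moreover:*

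1. *It induces Deligne's grading on $H^*(M_{\rm B},K)$ and $H^*_c(M_{\rm B},K)$.*
2. *For $z\in A$, the stalk $H^*(i_z^*F)$ and the costalk $H^*(i_z^!F)$ carry rational mixed Hodge structures whose Deligne grading is the induced one. Cup products, and the maps $H^*(M,K)\to H^*(i_z^*F)$ and $H^*(i_z^!F)\to H_c^*(M,K)$, are morphisms of mixed Hodge structures.*
3. *If $K=\pi_*\mathbb Q_Y$ with $\pi$ finite, then $H^1(i_z^*F)$ has weights at most $2$.*

*Proof.* We use the $\infty$-categorical enhancement of the operations on mixed Hodge modules [Tub23]. For compact $Q\subseteq S$ put
$$\mathfrak F(Q)=\varinjlim_{\overline M}R\Gamma\big(D_{\overline M}(Q),\,j_*K\big),\qquad j\colon M_{\rm B}\hookrightarrow\overline M .$$
This is an ind-object of $D^b(\mathrm{MHS})$, contravariant in $Q$.

Its underlying complex is the colimit of $R\Gamma(\mathcal U\cap M,K)$, where $\mathcal U$ runs through the neighbourhoods of the sets $D_{\overline M}(Q)$. By Proposition 3.3 and compactness, their preimages are cofinal among the neighbourhoods of $\hat h^{-1}(Q)$ in $\widehat M$. So are the sets where $|h|$ is large and $|h|^{-1}\cdot h$ is close to $Q$. Since $F$ is conic, the underlying complex of $\mathfrak F(Q)$ is therefore $R\Gamma(Q,F)$, functorially in $Q$.

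Deligne's grading now decomposes the functor $Q\mapsto R\Gamma(Q,F_{\mathbb C})$. Complexes of sheaves on $S$ embed fully faithfully into such functors, with image closed under summands [Lur09, 7.3.4.9]. So we obtain a decomposition of $F_{\mathbb C}|_S$.

A complex on $A$ that is constant along open rays is the same as a triple: its stalk $F_0$ at the origin, its restriction to $S$, and a map $F_0\to R\Gamma(S,F)$. Here that map is $R\Gamma(M_{\rm B},K)\to\mathfrak F(S)$. It is a morphism of Hodge complexes with fibre $R\Gamma_c(M_{\rm B},K)$. This gives the decomposition on $A$, and proves (1) and the case $z=0$ of (2).

For $z\ne0$ we may rescale so that $z\in S$. Let $Q$ be a small closed ball around $z$ in $S$. The stalk is $H^*(Q,F)$, and the costalk is $H^{*-1}(Q,\partial Q;F)$. Both are filtered colimits of groups, absolute or relative, attached to closed subvarieties of $\overline M$ with coefficients in $j_*K$. Restrictions, connecting maps and cup products of such groups are morphisms of mixed Hodge structures. The map from the costalk to $H_c^*$ factors by excision through $H^{*-1}(S,F)$. This proves (2).

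For (3), we show that $H^k(D,j_*\pi_*\mathbb Q_Y)$ has weights at most $2k$ for every closed subvariety $D$ of the boundary. Proper cohomological descent reduces this to a smooth compactification with simple normal crossing boundary. There $R^qj_*\mathbb Q$ is a sum of sheaves $\mathbb Q(-q)$ on closed strata, and $H^p$ of a proper variety has weights at most $p$. ∎

We call this decomposition the *Betti grading*.

## 4. Lagrangian fibrations and $P=W$ for pure constituents

Let $Y$ be as in Proposition 2.6, of dimension $2s$. Write $h$ also for $h\circ\pi$, and let $Y_z$ be the reduced fibre over $z$. By the decomposition theorem,
$$F:=h_*IC_Y\cong\bigoplus_{B,i}IC_B(L_B^i)[-i].$$
Fix a support $B$ of dimension $\delta$ and a general point $z\in B$. Let $L^i$ be the stalk of $L^i_B$ at $z$, and put $L=\bigoplus_iL^i$. The support conditions for intersection complexes give an intrinsic description:
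$$L^i=\operatorname{Im}\big(H^{i-\delta}(i_z^*i_B^!F)\to H^{i-\delta}(i_z^*F)\big).\tag{4.1}$$
In particular $L$ is a graded module over $H^*(Y_z)$. We have $i_z^!F=i_z^*i_B^!F[-2\delta]$, and Verdier duality between stalk and costalk induces perfect pairings $\langle\ ,\ \rangle\colon L^{-i}\otimes L^i\to\mathbb Q$.

### 4.1. The generic stalk of a support

This subsection uses only the Dolbeault structure.

**Proposition 4.1.**

1. *$L^i=0$ for $|i|>\delta$.*
2. *The rational form $\langle x,\omega^\delta y\rangle$ on $L^{-\delta}$ is definite.*
3. *Every element of $L_{\mathbb C}$ that is annihilated by $H^1(Y_z,\mathbb C)$ lies in $L^\delta_{\mathbb C}$.*

*Proof.* By [Kal06, Theorems 2.3 and 2.5], $Y$ has finitely many symplectic leaves, and the normalization of the closure of each leaf has symplectic singularities. On an equivariant resolution of such a closure the form has nonzero weight, so it is exact by Cartan's formula. An exact holomorphic form on a smooth projective variety is zero. Hence $Y_z$ meets each leaf in an isotropic subvariety.

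For $k>-2s$, the support of $\mathcal H^kIC_Y$ has dimension less than $-k$. It is invariant under local Hamiltonian flows, so it is a union of leaves. Thus it meets $Y_z$ in real dimension less than $-k$. It follows that $H^j(Y_z,IC_Y)=0$ for $j>0$, and that $H^0(Y_z,IC_Y)$ is a quotient of $H^{2s}(Y_z,\mathbb Q)$, which has type $(s,s)$.

With duality this gives (1). By relative hard Lefschetz, $L^{-\delta}$ has type $(s-\delta,s-\delta)$, and it is primitive by (1). Up to sign, the form in (2) polarizes it [Sai88, Théorème 5.3.1]. So this form is definite.

We prove (3) in four steps.

*Step 1: vector fields.* Choose linear functions $f_1,\dots,f_\delta$ on $A$ that restrict to local coordinates on $B$ at $z$. Let $\mathfrak v$ be the span of the Hamiltonian vector fields of the $f_j\circ h$. They are tangent to the fibres of $h$, so their flows are complete.

Since $z$ is general, at every point of $Y_z$ the image under $dh$ of the tangent space to the leaf contains $T_zB$. The leaf is symplectic. So $\dim\mathfrak v=\delta$, and a nonzero $v\in\mathfrak v$ has no zero on $Y_z$.

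*Step 2: contractions.* Let $Y'\subseteq Y$ be the locus where $f_j\circ h=f_j(z)$ for all $j$. By genericity $IC_Y$ restricts to $IC_{Y'}[\delta]$. Let $\widetilde Y\to Y'$ be a functorial log resolution of $(Y',Y_z)$. The flows lift to it. The preimage $D$ of $Y_z$ is a union of smooth projective varieties $D_b$, each invariant under the flows. Each $D_b$ is a divisor or a connected component of $\widetilde Y$.

By (4.1) and the decomposition theorem, the $H^*(Y_z)$-module $L$ is, up to shift, a direct summand of
$$\widetilde L=\operatorname{Im}\big(H^*_D(\widetilde Y)\to H^*(D)\big).$$
In degree $k$ the source has weights $\ge k$ and the target has weights $\le k$. So $\widetilde L$ is identified with the image of
$$\bigoplus_bH^*_{D_b}(\widetilde Y)\longrightarrow\bigoplus_bH^*(D_b).$$
Under the Thom isomorphisms, each entry of this map is an identity, a product with $c_1(N_{D_b})$, or a restriction to $D_b\cap D_{b'}$ followed by a Gysin map.

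Contraction with $v\in\mathfrak v$ is an odd derivation $\iota_v$ of $H^*(D_b,\mathbb C)=\bigoplus H^q(D_b,\Omega^p)$. It commutes with restriction to invariant submanifolds, and hence by duality with Gysin maps. It kills $c_1(N_{D_b})$, because $v$ lifts to the normal bundle. So $\widetilde L_{\mathbb C}$ is stable under the $\iota_v$. Being defined over $\mathbb R$, it is also stable under their conjugates $\bar\iota_v$.

*Step 3: dual classes.* Applying $v$ to the logarithms of the transition functions of an ample bundle gives a class in $H^1(Y_z,\mathcal O)$. Suitably scaled, it pulls back to $\iota_v\omega$ on each $D_b$. These pullbacks factor through $\operatorname{Gr}^0_FH^1(Y_z,\mathbb C)$. Deligne's splitting therefore gives $\alpha_v\in H^1(Y_z,\mathbb C)$, linear in $v$, whose pullback to $D_b$ is $\iota_v\omega\in H^{0,1}(D_b)$.

We claim that $\bar\iota_v\alpha_v\neq0$ on each $D_b$ if $v\ne0$. Represent $\omega$ by the pullback $\omega_0$ of a Fubini–Study form from $Y_z$. Write $\iota_v\omega_0=\bar\beta+\bar\partial u$ with $\beta$ holomorphic. Evaluate on $\bar v$, and integrate against a probability measure $\mu$ on $D_b$ that is invariant under the complex flow of $v$. The term $\bar v(u)$ integrates to zero. So the constant $\bar\beta(\bar v)$ equals $\int\omega_0(v,\bar v)\,d\mu$, which is nonzero by Step 1.

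*Step 4: conclusion.* For $v$ in a basis of $\mathfrak v$, list the classes $\alpha_v,\bar\alpha_v$ as $\alpha_1,\dots,\alpha_{2\delta}$, and the operators $\bar\iota_v,\iota_v$ as $\iota_1,\dots,\iota_{2\delta}$. The anticommutators $\iota_j\alpha_k+\alpha_k\iota_j$ are locally constant functions on $\coprod D_b$. By Step 3 they form an invertible matrix.

These functions preserve $\widetilde L_{\mathbb C}$. So do the entries of the inverse matrix, which are polynomials in them. After recombining the $\iota_j$, we may thus assume $\iota_j\alpha_k+\alpha_k\iota_j=\delta_{jk}$ on $\widetilde L_{\mathbb C}$.

If all the $\alpha_k$ kill $x\in L_{\mathbb C}$, these relations give
$$x=\alpha_1\cdots\alpha_{2\delta}\,\iota_{2\delta}\cdots\iota_1x .$$
Projecting to the summand $L_{\mathbb C}$ gives $x\in\alpha_1\cdots\alpha_{2\delta}L_{\mathbb C}$. By (1), this subspace lies in $L^\delta_{\mathbb C}$. ∎

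### 4.2. The Betti weights

**Theorem 4.2.** *If $P$ is a constituent of weight $w$ of a twistor complex, then ${}^pH^i(h_*P)$ is concentrated in Betti weight $w+2i$.*

*Proof.* By Proposition 2.6 it suffices to treat $\pi_*IC_Y$, with $w=2s$. Each $F^{[a]}$ is a summand of $F_{\mathbb C}$, hence a sum of shifted intersection complexes. So it suffices to show that $L^i$ has Betti weight $2s+2i$, for every support. By (4.1), $L^i$ is a rational subspace of the stalk whose complexification is graded. Say that an element of $L^i_{\mathbb C}$ of weight $a$ has *defect* $a-2s-2i$.

The duality pairing is a cup product into the costalk for the dualizing complex of $Y$, followed by the trace on compactly supported cohomology. By Proposition 3.4(2), it is a morphism of Betti mixed Hodge structures with values in $\mathbb Q(-2s)$. So it pairs opposite defects. By Lemma 2.5, the isomorphism $\omega^\delta\colon L^{-\delta}\to L^\delta$ preserves defects.

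The elements of negative defect in $L^{-\delta}_{\mathbb C}$ span a subspace defined over $\mathbb Q$, since it is cut out by a step of the weight filtration. This subspace is isotropic for the definite form of Proposition 4.1(2), so it is zero. That form is nondegenerate, so positive defects do not occur either. Hence $L^{-\delta}$ and $L^\delta$ have defect zero.

Suppose that some nonzero $x\in L^i_{\mathbb C}$ has negative defect, and take $i$ maximal. Then $i<\delta$. By Proposition 4.1(3), $\alpha x\neq0$ for some homogeneous $\alpha\in H^1(Y_z,\mathbb C)$. By Proposition 3.4(3), $\alpha$ has weight at most $2$. So $\alpha x\in L^{i+1}_{\mathbb C}$ has negative defect, a contradiction. By duality, positive defects do not occur either. ∎

## 5. The mixed $P=W$ identity

### 5.1. Proof of Theorem C

Let $K$ be a twistor complex. Put $F=h_*K$ and $E_k={}^pH^kF$. These carry Dolbeault weights, coming from $K_{\rm Dol}$, and the Betti grading, coming from $K_{\rm B}$. We treat $H=H^d(M,K)$. The proof for $H_c^d$ is the same. We complexify without changing notation.

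*Step 1: the filtrations are graded.* The Betti grading splits $W^{\rm B}$. It is compatible with $P^{\rm B}$ by functoriality, and with $P^{\rm Dol}$ because it is defined on $F$.

By Lemma 1.3, $W^{\rm Dol}_{l+d}H$ is the image of $H^d(M,K_{\le l})$, for a minimal Dolbeault weight truncation. Since $h$ is proper, $W^{\rm Dol}_{l+k}E_k$ is the image of ${}^pH^k(h_*K_{\le l})$. By Lemma 2.2(2), we get the same images from a minimal Betti truncation. The latter is monodromic, being an iterated extension of constituents of $K$. So both filtrations are graded.

By Lemma 1.3 again, $W^{\rm Dol}_{u+j}H^j(A,E_k)$ is the image of $H^j(A,W^{\rm Dol}_uE_k)$, so it is graded too.

*Step 2: a bound.* Suppose that $K$ has perverse cohomology only in degrees $m\in[m_1,m_2]$. We claim that
$$\operatorname{Gr}^{W^{\rm Dol}}_b\operatorname{Gr}^{P^{\rm Dol}}_kH^{[a]}\ne0\quad\Longrightarrow\quad b+2k-a-d\in[m_1,m_2].\tag{5.1}$$

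Filter $K$ by its perverse truncations, refined by the weight filtrations. By Lemma 2.2(1), this tower is the same for both lifts. It induces a filtration of $E_k$ compatible with both structures. Each graded piece is a subquotient of ${}^pH^{k-m}(h_*\operatorname{Gr}^W_w{}^pH^mK)$ for some $(m,w)$.

Such a piece has Dolbeault weight $u=w+k-m$. By Theorem 4.2 it has Betti weight $a=w+2(k-m)$. Hence $u+k-a=m$. Consequently $\operatorname{Gr}^{W^{\rm Dol}}_uE_k^{[a]}=0$ unless $u+k-a\in[m_1,m_2]$.

Now $\operatorname{Gr}^{P^{\rm Dol}}_kH$ is a subquotient of $H^{d-k}(A,E_k)$, compatibly with both structures. By Step 1, the space in (5.1) is a subquotient of $H^{d-k}(A,\operatorname{Gr}^{W^{\rm Dol}}_uE_k^{[a]})$ with $u=b-d+k$. This proves (5.1).

*Step 3: conclusion.* For arbitrary $K$ and fixed $a$, put
$$C_m(K)=\sum_{b+2k\le m+a+d}W^{\rm Dol}_b\cap P^{\rm Dol}_k\cap H^{[a]} .$$
The maps in the exact sequence
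$$H^d(M,{}^p\tau_{\le m}K)^{[a]}\longrightarrow H^{[a]}\longrightarrow H^d(M,{}^p\tau_{>m}K)^{[a]}$$
preserve $C_m$. By Lemma 2.2(3) and (5.1), $C_m$ is the whole space on the left and zero on the right. Therefore
$$C_m(K)=P^{\rm B}_m\cap H^{[a]}.$$

Any two finite filtrations of a vector space have a common splitting. Choose one for $W^{\rm Dol}$ and $P^{\rm Dol}$ on each $H^{[a]}$. By the last equality it also splits $P^{\rm B}$, with $m=b+2k-a-d$. ∎

### 5.2. Proofs of Theorem A and Corollary D

Apply Theorem C to $K=\mathbb Q_Z$, using Lemma 2.3. Replacing $(m,k)$ by $(m-2r,k-r)$ does not change the relation. This proves Theorem A.

The filtrations $W^{\rm B}$ and $P^{\rm B}$ are determined by $Z_{\rm B}$. By Step 1 above, so is $W^{\rm Dol}$. The relation expresses $k$ through $a$, $m$ and $b$, which proves Corollary D(1).

For $K=IC_Z[-2r]$, the only perverse degree is $2r$, and $H^d$ has Dolbeault weight $d$ by Lemma 1.3. In normalized indices $m=0$ and $b=d$, so $a=2k$. This proves Corollary D(2). ∎

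### 5.3. Proof of Theorem B

Let $X$ and $G$ be arbitrary, and let $Z$ be a union of irreducible components of $M$, of dimension $2r$. By §2.3, the results above apply to the constituents of $\mathbb Q_Z$.

**Lemma 5.1.** *Let $P$ be a constituent of $\mathbb Q_Z$ of weight $w$. Then $w$ is even, and the Betti Hodge structure on $H^e(P_x)$ is pure of weight $w+e$ for all $x$ and $e$.*

*Proof.* Let $T$ be the support of $P$. At a general $x\in T$, the Dolbeault and de Rham Hodge structures on $P_x$ agree, by Proposition 2.6. The de Rham and Betti structures agree as well. Indeed, $\operatorname{Gr}^W_w{}^pH^m\mathbb Q_Z$ is a cohomology object of the complex of Hodge modules ${}^pH^w\epsilon_{\bullet*}\mathbb Q$, and the hypercoverings of Lemma 2.3 are analytically isomorphic.

Let $\sigma$ be the involution $\theta\mapsto-\theta$. It preserves $Z$ and $T$, and induces an isomorphism $P_{\sigma x}\cong P_x$. On $M_{\rm Dol}$ it is algebraic, so this isomorphism preserves Hodge types. On $M_{\rm B}$ it is composition with the Cartan involution of $G$, which is anti-regular. So the same isomorphism exchanges the types $(p,q)$ and $(q,p)$. Hence only types $(p,p)$ occur, and $w-\dim T$ is even. So $w$ is even.

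By the theorems of Goldman–Millson and Simpson [Sim94, §10], the formal neighbourhood of any point of $M_{\rm B}$ is that of the vertex in a reductive quotient of a quadratic cone. This quotient has a contracting $\mathbb C^*$-action, which preserves its components. By Artin approximation, $(Z,x)$ therefore has a common étale neighbourhood with the vertex of a variety with contracting $\mathbb C^*$-action. The constituents of the constant sheaf on that variety are conic by Lemma 1.2. So their stalks at the vertex are pure by Lemma 1.3. ∎

**Lemma 5.2.** *Every constituent of $\mathbb Q_Z$ of type $(m,w)$ satisfies $w-2m\ge-2r$.*

*Proof.* We use descending induction on the dimension $2s$ of the support $T$ of the constituent $P$. Let $x\in T$ be general. The tower of Step 2 in §5.1 gives a spectral sequence of Betti mixed Hodge structures converging to the stalk $(\mathbb Q_Z)_x=\mathbb Q$. The term $P[-m]$ contributes in degree $e=m-2s$, with weight $w-2s$.

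Differentials leaving this term go to constituents with $m'\le m$. These have no stalk cohomology at $x$ in degrees above $m'-2s\le e$. So those differentials vanish.

If part of the term survives, then $e=0$ and $w=m=2s$. Hence $w-2m=-2s\ge-2r$.

Otherwise the term is hit from degree $e-1$ by a constituent $P'$ of type $(m',w')$ with $m'\ge m$. Since $e-1<m'-2s$, the support of $P'$ is strictly larger than $T$. Comparing weights by Lemma 5.1 gives $w'+e-1-m'=w-2s$, that is,
$$w-m=w'-m'-1 .$$
Both $w$ and $w'$ are even, so $m'\ge m+1$. Therefore $w-2m\ge w'-2m'\ge-2r$. ∎

By Step 2 of §5.1, every Betti weight of ${}^pH^{k+r}h_*\mathbb Q_Z$ has the form $a=w+2(k+r-m)$, where $(m,w)$ is the type of a constituent. By Lemmas 5.1 and 5.2, $a$ is even and $a\ge2k$. So, in the normalized indices of Theorem A, every nonzero summand has $a$ even and
$$a-2k=(b-d)-m\ \ge\ 0 .$$
This gives both inclusions of Theorem B. Each of them is an equality for all indices exactly when this common number vanishes on every nonzero summand. ∎

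## 6. An explicit example

The correction terms are needed even when $\pi_1(X)$ has an abelian subgroup of index two. Let $\mathcal A$ be an abelian variety of dimension $g\ge2$, and let $\tau$ be a point of order two on an elliptic curve $E$. Let $X$ be the quotient of $\mathcal A\times E$ by $(x,y)\mapsto(-x,y+\tau)$. Then $\pi_1(X)=\Lambda\rtimes\mathbb Z^2$ with $\Lambda=\mathbb Z^{2g}$, and the two generators $t_1,t_2$ of $\mathbb Z^2$ act by $-1$ and $1$. Take $G=\mathrm{SL}_2$.

A semisimple representation restricts to $\chi\oplus\chi^{-1}$ on $\Lambda$.

* If $\chi^2\ne1$, then $t_1$ exchanges the two eigenlines and $t_2$ acts by $\pm1$. Taking closures gives two components $Z_\pm$, each homeomorphic to $(\mathbb C^*)^{2g}$ modulo inversion.
* If $\chi^2=1$, then $t_1,t_2$ form an arbitrary commuting semisimple pair. This gives $2^{2g}$ components $Z_\chi$, each homeomorphic to $(\mathbb C^*)^2$ modulo inversion.

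Each $Z_\pm$ meets each $Z_\chi$ in one point, and there are no other intersections. So $M$ is connected and $r=g$. Since the components are finite quotients of tori, the Mayer–Vietoris sequence gives the following indices.

| classes | $d$ | $a$ | $m$ | $b$ | $k$ |
|---|---|---|---|---|---|
| $H^0(M)$ | $0$ | $0$ | $0$ | $0$ | $0$ |
| $H^{j}(Z_\pm)$, $j>0$ even | $j$ | $2j$ | $0$ | $j$ | $j$ |
| $H^2(Z_\chi)$ | $2$ | $4$ | $2-2g$ | $2$ | $3-g$ |
| $H^1$ of the incidence graph | $1$ | $0$ | $1-2g$ | $0$ | $1-g$ |

In the last two rows $a-2k=(b-d)-m=2g-2>0$. The first and last rows have the same Betti weight and different perverse degrees, so no shift of indices restores $P=W$. The last row has $m\ne0$ and $b\neq d$, so neither of the two additional filtrations can be omitted from Theorem A.

## References

[BBD82] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

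[BFGKNU26] B. Bolognese, C. Felisetti, A. Gross, A. Küronya, G. Nam, M. Ulirsch, *P = W conjectures for varieties with nilpotent fundamental group*, arXiv:2611.21437.

[BKU23] B. Bolognese, A. Küronya, M. Ulirsch, *P = W phenomena on abelian varieties*, preprint (2023).

[BM97] E. Bierstone, P. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997).

[Bon10] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).

[Dav21] B. Davison, *Nonabelian Hodge theory for stacks and a stacky P=W conjecture*, arXiv:2112.10830.

[dCHM12] M. de Cataldo, T. Hausel, L. Migliorini, *Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$*, Ann. of Math. 175 (2012).

[dCM20] M. de Cataldo, D. Maulik, *The perverse filtration for the Hitchin fibration is locally constant*, Pure Appl. Math. Q. 16 (2020).

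[Del74] P. Deligne, *Théorie de Hodge III*, Publ. Math. IHÉS 44 (1974).

[Fal93] G. Faltings, *Stable $G$-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[FM22] C. Felisetti, M. Mauri, *P=W conjectures for character varieties with symplectic resolution*, J. Éc. polytech. Math. 9 (2022).

[GS69] P. Griffiths, W. Schmid, *Locally homogeneous complex manifolds*, Acta Math. 123 (1969).

[Hit87] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[HMMS22] T. Hausel, A. Mellit, A. Minets, O. Schiffmann, *$P=W$ via $\mathcal H_2$*, arXiv:2209.05429.

[HS26] P. Huang, T. Su, *The geometric P=W conjecture for reductive groups*, arXiv:2612.20976.

[Kal06] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. Reine Angew. Math. 600 (2006).

[KNPS15] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).

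[Lur09] J. Lurie, *Higher Topos Theory*, Princeton University Press (2009).

[Moc16] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).

[MS24] D. Maulik, J. Shen, *The P=W conjecture for $\mathrm{GL}_n$*, Ann. of Math. 200 (2024).

[MSY25] D. Maulik, J. Shen, Q. Yin, *Perverse filtrations and Fourier transforms*, Acta Math. 234 (2025).

[Ngo10] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).

[Par12] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).

[Sai88] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).

[Sai90] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[She17] V. Shende, *The weights of the tautological classes of character varieties*, IMRN (2017); arXiv:1411.4975.

[Sim94] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHÉS 80 (1994).

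[Sim97] C. Simpson, *The Hodge filtration on nonabelian cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[SS25] N. Sagman, P. Smillie, *Local asymptotics for Hitchin's equations and high energy harmonic maps*, arXiv:2502.01395.

[Su26] T. Su, *The P=W conjecture for reductive groups*, arXiv:2611.39492.

[Tem12] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case*, Duke Math. J. 161 (2012).

[Tir19] A. Tirelli, *Symplectic resolutions for Higgs moduli spaces*, Proc. Amer. Math. Soc. 147 (2019).

[Tub23] S. Tubach, *On the Nori and Hodge realisations of Voevodsky motives*, arXiv:2309.11999.

[Vin96] E. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996).
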